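\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fct}[thm]{Fact}

\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\II}{\mathrm{II}}

\title{Martingale chains and property (T) for unitary groups of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Connes and Jones defined property (T) for a \(\II_1\)-factor through its bimodules. The unitary group of the factor is a Polish group, so one can ask whether it has property (T) in Kazhdan's original sense. We prove that the two properties are equivalent: a \(\II_1\)-factor with separable predual has property (T) if and only if its unitary group has a compact Kazhdan set. This is the counterpart for property (T) of de la Harpe's characterization of injective factors. Together with a theorem of Bekka, it determines all factors whose unitary group is Kazhdan.

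\smallskip

The proof adapts the local-to-global method of Avraham-Re'em and Peterzil, in which a global quantity is bounded by an \(\ell^1\)-sum of martingale increments along a chain of subgroups. We run the martingale in an arbitrary unitary representation, along the unitary groups of shrinking corners. Averaging over finite dimensional unitary groups shows that on a small corner an almost invariant vector is governed by a single bimodule, and there the rigidity of the factor applies. No classification of representations is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(M\) be a \(\II_1\)-factor with trace \(\tau\). All factors in this paper have separable predual, so the unitary group \(U(M)\) is Polish in the strong operator topology, which is given by the bi-invariant metric \(\|u-v\|_2\). Two rigidity properties with the same name are attached to this situation. The factor has \emph{property (T)} of Connes--Jones \cite{CJ} if every \(M\)-bimodule with almost central vectors has a nonzero central vector. The group has \emph{Kazhdan's property (T)} if every continuous unitary representation with almost invariant vectors, uniformly on compact sets, has a nonzero invariant vector. See Section~\ref{sct:gen} for the precise definitions.

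\smallskip

For amenability, the comparison between the algebra and the group was made by de la Harpe: \(M\) is injective if and only if \(U(M)\) is amenable \cite{dlH}. For the \(C^*\)-algebraic side of that problem see \cite{AST,Ozawa}. The study of property (T) for unitary groups began with Bekka \cite{Bekka}, who proved that \(U(\ell^2)\) is a Kazhdan group, using the classification of its representations by Kirillov and Olshanski \cite{Kirillov,Olshanski}. After work of Tsankov and Evans--Tsankov \cite{Tsankov,ET}, Ibarluc\'ia extended this to all Roelcke precompact Polish groups \cite{Ibarlucia}.

\smallskip

These results do not reach \(U(M)\), because a noncompact Polish group with a bi-invariant metric is never Roelcke precompact. For groups with invariant metrics, Pestov found an obstruction: an amenable such group, with enough unitary representations and a finite Kazhdan set, is precompact \cite{Pestov}. In the parallel setting of equivalence relations, Carderi--Giraud--Le Ma\^itre characterized property (T) of the relation by strong ergodicity of the non-free actions of its full group \cite{CGL}, a condition different from Kazhdan's. This line of work leaves the following question.

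\smallskip
\begin{center}
\begin{minipage}{0.94\textwidth}
\emph{Is property (T) of a \(\II_1\)-factor equivalent to Kazhdan's property (T) of its unitary group?}
\end{minipage}
\end{center}
\smallskip

The passage from the group to the factor is soft, since \(U(M)\) acts on every bimodule by conjugation. The difficulty is in the other direction, for which we know of no earlier proof for any \(\II_1\)-factor. The group also acts by \(u^{\otimes k}\otimes\bar u^{\otimes l}\) on every Hilbert space carrying \(k\) left and \(l\) right commuting normal actions of \(M\). The hypothesis on \(M\) concerns only \(k=l=1\), whereas a Kazhdan set has to work for all representations at once. Our main result answers the question.

\begin{mainthm}\label{mthm1}
A \(\II_1\)-factor \(M\) has property (T) if and only if \(U(M)\) has Kazhdan's property (T).
\end{mainthm}

The Kazhdan set is assembled by a martingale inequality. It is modeled on the inequality of Avraham-Re'em--Peterzil \cite[\S3]{ARP}, which they developed for the nonsingular Borel lifting problem. For a unitary representation \(\sigma\) and a subgroup \(L\), write \(P_L\) for the projection onto the \(L\)-invariant vectors, and for a probability measure \(\mu\) write \(\sigma(\mu)=\int\sigma(g)\,d\mu(g)\).

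\begin{mainthm}\label{mthm2}
Let \(G\) be a Polish group with a compatible bi-invariant metric, and let \(G=L_0\geq L_1\geq\dotsm\) be closed subgroups whose diameters tend to \(0\). Suppose there are compactly supported probability measures \(\mu_j\) on \(L_j\) and numbers \(\epsilon_j\) such that, for every unitary representation \(\sigma\) of \(G\),
\[\big\|\sigma(\mu_j)\big(P_{L_{j+1}}-P_{L_j}\big)\big\|\leq\epsilon_j,\quad j\geq0,\qquad\text{and}\qquad\ell:=\sum\nolimits_{j\geq0}\epsilon_j<1.\]
Then \(G\) has property (T). In fact, there is a compact set \(Q\subseteq G\) such that, for every \(\sigma\) and every vector \(\xi\),
\[(1-\ell)\,\|\xi-P_G\xi\|\leq\sup\nolimits_{g\in Q}\|\sigma(g)\xi-\xi\|.\]
\end{mainthm}

By \cite{CJ}, an ICC group \(\Gamma\) has property (T) exactly when \(L(\Gamma)\) does. So Theorem~\ref{mthm1} says that \(\Gamma\) is a Kazhdan group if and only if \(U(L(\Gamma))\) is. In particular, the following are Kazhdan groups:
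\begin{itemize}
\item \(U(L(\mathrm{PSL}_n(\mathbb Z)))\), for \(n\geq3\);
\item \(U(L^\infty(\mathbb T^n)\rtimes\mathrm{SL}_n(\mathbb Z))\), for \(n\geq3\).
\end{itemize}
In Appendix~\ref{app:inf} we deduce from Bekka's theorem that infinite factors always have Kazhdan unitary groups. Thus, the only factors whose unitary groups fail property (T) are the \(\II_1\)-factors without property (T). The Kazhdan sets we construct are compact and infinite, and we do not know whether finite ones exist.

\subsection{About the proof}

Avraham-Re'em and Peterzil decompose a function on a compact group along a chain of subgroups, using the conditional expectations onto invariant functions. They estimate each increment by local data and add the estimates in \(\ell^1\). For the hyperfinite factor they take a chain of corner subgroups of \(U(n)\). We take this idea from them. We replace the conditional expectations by the projections \(P_L\), and the chain by the unitary groups of corners \(qMq\) with \(\tau(q)\to0\). Theorem~\ref{mthm2} then reduces the problem to one increment. It suffices to show that an almost invariant vector has almost no \(U(qMq)\)-invariant component, apart from its \(U(M)\)-invariant one.

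\smallskip

This is proved by a second passage from local to global. Fix a corner \(p\) orthogonal to \(q\), and cut it into \(r\) equal pieces. Averaging over a group \(U(n)\), with \(n\) of order \(r\), shows that up to an error \(O(1/r)\) each piece acts through a representation of \emph{level one}. Such representations are controlled by bimodules, so property (T) of \(M\) removes their contribution. We are left with \(r\) errors of size \(O(1/r)\). This is the regime of bounded length and vanishing scale of \cite[Thm.~2]{ARP}. The noncommutative Grothendieck inequality allows us to add these errors in squares, and the total error \(O(r^{-1/2})\) tends to \(0\).

\smallskip

Some further ideas have earlier sources. Compressing a representation to the vectors fixed by a corner subgroup is Olshanski's method for the classical infinite dimensional groups \cite{Olshanski}. Compact Kazhdan sets made of infinite products occur in Pestov's proof that property (T) passes to infinite direct products \cite{Pestov}. The soft direction of Theorem~\ref{mthm1} is the familiar reduction to almost tracial vectors; cf.\ \cite[\S4]{Popa}.

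\section{Property (T): generalities}\label{sct:gen}

\subsection{Kazhdan groups}

A {\bf representation} always means a strongly continuous unitary representation. A topological group \(G\) has {\bf property (T)} if there are a compact set \(Q\subseteq G\) and \(\epsilon>0\) with the following property: a representation \(\sigma\) has a nonzero invariant vector as soon as it has a unit vector \(\xi\) with \(\sup_{g\in Q}\|\sigma(g)\xi-\xi\|<\epsilon\).

\smallskip

For a subgroup \(L\leq G\), the vector \(P_L\xi\) is the element of least norm in the closed convex hull of \(\sigma(L)\xi\). Hence
\begin{equation}\label{eq:hull}
\|\xi-P_L\xi\|\leq\sup\nolimits_{g\in L}\|\sigma(g)\xi-\xi\|\leq2\|\xi-P_L\xi\|.
\end{equation}
The projection \(P_L\) commutes with every bounded operator that commutes with \(\sigma(L)\), and with \(\sigma(g)\) whenever \(g\) normalizes \(L\). If \(L\) is compact, then \(P_L\) is the Haar average of \(\sigma\) over \(L\).

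\begin{defn}
An {\bf almost invariant net} for \(G\) is a net \((\sigma_i,\xi_i)\) of representations and vectors with \(\|\xi_i\|\leq1\), such that
\[\int_G\|\sigma_i(g)\xi_i-\xi_i\|^2\,d\nu(g)\to0\]
for every compactly supported probability measure \(\nu\) on \(G\).
\end{defn}

In an almost invariant net, \(\|\sigma_i(g)\xi_i-\xi_i\|\to0\) for every \(g\in G\), and \(\|P_B\xi_i-\xi_i\|\to0\) for every compact subgroup \(B\). Here and below, an operator such as \(P_B\), when applied to \(\xi_i\), is taken in the representation \(\sigma_i\). If \(L\) is a closed subgroup and \(S_i\) are projections commuting with \(\sigma_i(L)\), then the vectors \(S_i\xi_i\) form an almost invariant net for \(L\), in the representations on \(\ran S_i\).

\subsection{Factors with property (T)}

An \(M\)-{\bf bimodule} is a Hilbert space with commuting normal unital representations of \(M\) and \(M^{\mathrm{op}}\). A vector \(\zeta\) is {\bf central} if \(x\zeta=\zeta x\) for all \(x\in M\), and we write \(P_c\) for the projection onto the central vectors. The \(\II_1\)-factor \(M\) has {\bf property (T)} if there are a finite set \(F\subset M\) and \(\epsilon>0\) such that every bimodule containing a unit vector \(\zeta\) with \(\max_{x\in F}\|x\zeta-\zeta x\|<\epsilon\) has a nonzero central vector. We need the following quantitative form \cite[Prop.~1]{CJ}.

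\begin{thm}[Connes--Jones]\label{thm:CJ}
If the \(\II_1\)-factor \(M\) has property (T), then there are a finite set \(F\subset U(M)\) and \(C>0\) such that every vector \(\zeta\) of every \(M\)-bimodule satisfies
\[\|\zeta-P_c\zeta\|\leq C\max\nolimits_{u\in F}\|u\zeta-\zeta u\|.\]
\end{thm}

Property (T) passes to corners of trace \(1/n\). Indeed, write \(M=M_n(N)\) and let \(W\) be an \(N\)-bimodule. The central vectors of the \(M\)-bimodule \(M_n(W)\) are the matrices \(\diag(\zeta,\dotsc,\zeta)\) with \(\zeta\) central. So the inequality for \(M\) gives one for \(N\), in terms of the matrix entries of the elements of \(F\).

\subsection{Corner groups}

For a projection \(p\) in a \(\II_1\)-factor \(M\), the {\bf corner group} is
\[G_p:=\{u\in U(M):u(1-p)=1-p\}\cong U(pMp).\]
We abbreviate \(P_p:=P_{G_p}\). Every \(u\in G_p\) satisfies \(\|u-1\|_2\leq2\tau(p)^{1/2}\). If \(p\) and \(q\) are orthogonal, then \(G_p\) and \(G_q\) commute, and so do \(P_p\) and \(P_q\). We write \(e_{ab}\) for the matrix units of \(M_n(N)\), and \(U(n)\) for its group of scalar unitary matrices.

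\smallskip

A {\bf rotation} in \(M_2(N)\) is a unitary of the form
\[R(b):=\exp\begin{pmatrix}0&-b^*\\ b&0\end{pmatrix},\qquad b\in N,\ \|b\|\leq\pi/2.\]

\begin{lem}\label{lem:gen}
Let \(N\) be a \(\II_1\)-factor.
\begin{enumerate}
\item There are four projections of trace \(1/2\) in \(M_2(N)\), such that every unitary of \(M_2(N)\) is a product of five elements, each lying in one of their corner groups.
\item Products of \(19\) rotations are \(\|\cdot\|_2\)-dense in \(U(M_2(N))\).
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:gen}]
Let \(u\in U(M_2(N))\). Since \(N\) is finite, we can write \(u_{11}=v_1|u_{11}|\) and \(u_{21}=v_2|u_{21}|\) with \(v_1,v_2\) unitary. As \(|u_{11}|^2+|u_{21}|^2=1\), we have \(|u_{11}|=\cos a\) and \(|u_{21}|=\sin a\) for some \(0\leq a\leq\pi/2\) in \(N\). The unitaries \(u\) and \(\diag(v_1,v_2)R(a)\) have the same first column, so
\begin{equation}\label{eq:CS}
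u=\diag(v_1,1)\,\diag(1,v_2)\,R(a)\,\diag(1,w)
\end{equation}
for some \(w\in U(N)\). Let \(f_\pm\in M_2(\mathbb C)\) be the spectral projections of \(e_{21}-e_{12}\) for the eigenvalues \(\pm i\). Then \(R(a)=e^{ia}f_++e^{-ia}f_-\in G_{f_+}G_{f_-}\). This proves (1), with the projections \(e_{11},e_{22},f_+,f_-\).

\smallskip

For (2), put \(t(v):=\diag(v,v^*)\) for \(v\in U(N)\). Then \(t(v)=R(\frac\pi2v^*)R(-\frac\pi2)\), and
\[t(v)\,t(w)\,t\big((wv)^*\big)=\diag(vwv^*w^*,1).\]
So \(\diag(c,1)\), and likewise \(\diag(1,c)\), is a product of six rotations for every commutator \(c\). Commutators are dense in \(U(N)\). Indeed, every unitary is a \(\|\cdot\|_2\)-limit of unitaries \(\sum_{j=1}^m\lambda_jf_j\), with \(m\to\infty\) and orthogonal projections \(f_j\) of trace \(1/m\). After changing \(\lambda_m\), we may assume that \(\prod_j\lambda_j=1\). Such a unitary is the commutator of a diagonal unitary and a cyclic shift in a copy of \(M_m(\mathbb C)\). Now (2) follows from \eqref{eq:CS}.
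\end{proof}

\section{A spectral gap inequality via martingales}

Along a decreasing chain of subgroups the projections onto invariant vectors increase, so \((P_{L_j}\xi)_{j\geq0}\) is a martingale. We apply a product of averaging operators to its increments.

\begin{proof}[Proof of Theorem~\ref{mthm2}]
Put \(Q_j:=\operatorname{supp}\mu_j\), and let \(Q\) be the closure of \(\bigcup_{J\geq0}Q_0Q_1\dotsm Q_J\). For \(J>j\), every element of \(Q_0\dotsm Q_J\) is within distance \(\operatorname{diam}L_{j+1}\) of the compact set \(Q_0\dotsm Q_j\). Thus \(Q\) is totally bounded. A compatible bi-invariant metric on a Polish group is complete, so \(Q\) is compact.

\smallskip

Fix a representation \(\sigma\), and put \(A_j:=\sigma(\mu_j)\) and \(\Delta_j:=P_{L_{j+1}}-P_{L_j}\). For \(m>j\), the operator \(A_m\) is the identity on \(\ran\Delta_j\). This gives the telescoping identity
\[A_0\dotsm A_J\big(P_{L_{J+1}}-P_G\big)=\sum\nolimits_{j=0}^JA_0\dotsm A_{j-1}\,A_j\Delta_j.\]
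Each \(A_j\) is a contraction, so the norm of this operator is at most \(\sum_j\epsilon_j=\ell\).

\smallskip

Given \(\xi\), put \(\eta:=\xi-P_G\xi\) and \(\delta:=\sup_{g\in Q}\|\sigma(g)\xi-\xi\|\). The operator \(A_0\dotsm A_J\) is an average of \(\sigma\) over \(Q\), so \(\|\eta-A_0\dotsm A_J\eta\|\leq\delta\). As \(P_G\eta=0\), we get
\[\|\eta\|\leq\delta+\|A_0\dotsm A_J\eta\|\leq\delta+\ell\|\eta\|+\|\eta-P_{L_{J+1}}\eta\|.\]
The last term tends to \(0\) as \(J\to\infty\), by \eqref{eq:hull} and the continuity of \(\sigma\). Hence \((1-\ell)\|\eta\|\leq\delta\).
\end{proof}

\section{Representations of bounded level}

\subsection{The level}

Let \(M\) be a \(\II_1\)-factor and let \(\sigma\) be a representation of \(U(M)\) on \(\mathcal H\). For a projection \(e\in M\), write
\[\sigma(\exp(ite))=\exp(itZ(e)),\quad t\in\mathbb R.\]
The self-adjoint operator \(Z(e)\) has integer spectrum. If \(e\) and \(f\) are orthogonal, then \(Z(e)\) and \(Z(f)\) commute, and \(Z(e+f)=Z(e)+Z(f)\) on their joint eigenspaces.

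\begin{defn}
The representation \(\sigma\) has {\bf level at most \(k\)} if \(\|Z(e)\|\leq k\) for every projection \(e\in M\).
\end{defn}

For example, conjugation on a bimodule has level at most one.

\begin{lem}\label{lem:diff}
Suppose that \(\sigma\) has level at most \(k\). Then there is a complex linear map \(d\sigma:M\to B(\mathcal H)\), preserving adjoints and commutators, such that \(\|d\sigma(x)\|\leq4k\|x\|\) and
\[\sigma(e^{ia})=e^{i\,d\sigma(a)},\qquad\sigma(u)\,d\sigma(x)\,\sigma(u)^*=d\sigma(uxu^*),\]
for all \(x\in M\), \(a=a^*\in M\) and \(u\in U(M)\).
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
A positive \(a\) with finite spectrum is a combination \(\sum_jc_jf_j\) of commuting projections, with \(c_j\geq0\) and \(\sum_jc_j=\|a\|\). Hence \(\|\sigma(e^{ia})-1\|\leq k\|a\|\). By strong continuity this holds for every positive \(a\). Taking positive and negative parts, \(\|\sigma(e^{ia})-1\|\leq2k\|a\|\) for every self-adjoint \(a\). Thus \(\sigma\) is a norm continuous homomorphism of Banach--Lie groups, and so it is smooth. Let \(d\sigma\) be the complexification of its differential. Then \(\|d\sigma(a)\|\leq2k\|a\|\) for self-adjoint \(a\), and the assertions follow.
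\end{proof}

In this situation \(d\sigma(e)=Z(e)\). Every unitary of \(pMp\) is an exponential, and the projections span a norm dense subspace of \(pMp\). Therefore, a vector is \(G_p\)-invariant if and only if it is annihilated by \(d\sigma(pMp)\), if and only if it is annihilated by \(Z(f)\) for all \(f\leq p\).

\subsection{Averaging bounds the level}

The next proposition applies to arbitrary representations. It uses the following classical description of complex spherical harmonics; see \cite{Folland} and \cite[Ch.~12]{Rudin}.

\begin{fct}\label{fct:harm}
Let \(n\geq2\). The irreducible representations of \(U(n)\) having a nonzero vector fixed by \(1\oplus U(n-1)\) are the spaces \(V^{a,b}\) of harmonic polynomials on \(\mathbb C^n\) of bidegree \((a,b)\), for \(a,b\geq0\). The fixed vector is unique up to a scalar. The matrix \(\diag(z,1,\dotsc,1)\) multiplies it by \(z^j\), where \(|j|=|a-b|\). Moreover,
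\[\dim V^{a,b}=\frac{n+a+b-1}{n-1}\binom{n+a-2}{a}\binom{n+b-2}{b}.\]
\end{fct}

The dimension increases with \(a\) and with \(b\). So if \(|a-b|>k\), then \(\dim V^{a,b}\geq\dim V^{k+1,0}=\binom{n+k}{k+1}\).

\begin{prop}\label{prop:level}
Let \(p,q\) be nonzero orthogonal projections in a \(\II_1\)-factor \(M\), with \(\tau(q)=(n-1)\tau(p)\) for an integer \(n\geq2\). There is a compact subgroup \(B\leq U(M)\) with the following property. For every representation \(\sigma\) of \(U(M)\) and every \(k\geq1\), there is a projection \(S\leq P_q\) commuting with \(\sigma(G_p)\), such that the representation of \(G_p\cong U(pMp)\) on \(\ran S\) has level at most \(k\), and
\[\|(P_q-S)P_B\|\leq\binom{n+k}{k+1}^{-1/2}.\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Identify \((p+q)M(p+q)\) with \(M_n(\mathbb C)\otimes N\), where \(N=pMp\) and \(p=e_{11}\otimes1\). Let \(B:=U(n)\otimes1\leq G_{p+q}\), and put
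\[\delta:=\binom{n+k}{k+1}^{-1},\qquad T:=P_qP_BP_q,\qquad S:=\mathbf 1_{(\delta,1]}(T).\]
Then \(S\leq P_q\) and \(\|(P_q-S)P_B\|^2=\|(P_q-S)T(P_q-S)\|\leq\delta\).

\smallskip

For \(u\in U(N)\), the element \(1\otimes u\) commutes with \(B\) and normalizes \(G_q\), so its image commutes with \(T\). On \(\ran P_q\) it acts in the same way as \(u\in G_p\). Hence \(T\) and \(S\) commute with \(\sigma(G_p)\).

\smallskip

Suppose that the level on \(\ran S\) is not at most \(k\). Then there are a projection \(e\in N\) and a unit vector \(\eta\in\ran S\) with \(Z(e_{11}\otimes e)\eta=j\eta\) and \(|j|>k\). By the definition of \(S\),
\begin{equation}\label{eq:big}
\|P_B\eta\|^2=\langle T\eta,\eta\rangle>\delta.
\end{equation}
Consider the commuting groups \(B_1:=U(n)\otimes e\) and \(B_2:=U(n)\otimes(1-e)\), each extended by the identity. The group \(B\) is the diagonal of \(B_1\times B_2\). Decompose the representation space under \(B_1\) as \(\bigoplus_VV\otimes\mathcal H_V\), where \(V\) runs over the irreducible representations of \(U(n)\), and \(B_2\) acts on \(\mathcal H_V\) by a representation \(\theta_V\). Each summand is preserved by \(P_B\).

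\smallskip

The vector \(\eta\) is fixed by \((1\oplus U(n-1))\otimes e\leq G_q\). By Fact~\ref{fct:harm}, it has the form \(\eta=\sum_Vv_V\otimes w_V\) with unit vectors \(v_V\), and only spaces with \(\dim V\geq1/\delta\) occur. By the Schur orthogonality relations, the operator \(\dim V\cdot\int\langle gv_V,v_V\rangle\,\theta_V(g)\,dg\) is an orthogonal projection. Therefore,
\[\|P_B\eta\|^2=\sum_V\int_{U(n)}\langle gv_V,v_V\rangle\langle\theta_V(g)w_V,w_V\rangle\,dg\leq\sum_V\frac{\|w_V\|^2}{\dim V}\leq\delta,\]
which contradicts \eqref{eq:big}.
\end{proof}

\subsection{Level one}

Here property (T) of the factor enters the argument.

\begin{prop}\label{prop:one}
Let \(N\) be a \(\II_1\)-factor with property (T), and let \((\sigma_i,\eta_i)\) be an almost invariant net for \(U(M_2(N))\) in which every \(\sigma_i\) has level at most one. Then
\[\|\eta_i-P_{e_{11}}\eta_i\|\to0.\]
\end{prop}

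\begin{proof}[Proof of Proposition~\ref{prop:one}]
Replacing \(\eta_i\) by \(P_{U(2)}\eta_i\), we may assume that \(\eta_i\) is \(U(2)\)-invariant. We fix \(i\) and drop it from the notation. For \(a=1,2\) put \(P_a:=P_{e_{aa}}\) and \(Z_a:=Z(e_{aa})\), and let
\[\mathcal H_0:=\ker Z_1\cap\ker Z_2,\qquad W:=\ker(Z_1-1)\cap\ker(Z_2+1),\qquad D:=\{\diag(u,u):u\in U(N)\}.\]
Both subspaces are invariant under \(G_{e_{11}}\times G_{e_{22}}\). The vectors \(\eta\) and \(w:=(1-P_1)\eta\) lie in \(\mathcal H_0\).

\smallskip

We first show that \(P_2w=w\). Let \(f_1\leq e_{11}\) and \(f_2\leq e_{22}\) be projections. On \(\mathcal H_0\) we have
\[Z(f_1+f_2)=Z(f_1)+Z(f_2),\qquad Z(f_1+e_{22}-f_2)=Z(f_1)-Z(f_2).\]
Both operators have norm at most \(1\). So the joint eigenvalues \((j_1,j_2)\) of \(Z(f_1)\) and \(Z(f_2)\) on \(\mathcal H_0\) are integers with \(|j_1|+|j_2|\leq1\), and hence \(Z(f_2)Z(f_1)\eta=0\). Varying \(f_2\), we get \(Z(f_1)(1-P_2)\eta=(1-P_2)Z(f_1)\eta=0\). Varying \(f_1\), we get \((1-P_1)(1-P_2)\eta=0\), as required. In particular, the orbits of \(w\) under \(D\) and under \(G_{e_{11}}\) coincide, so
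\begin{equation}\label{eq:PD}
P_Dw=P_1w=0.
\end{equation}

Next we show that \(W\) is an \(N\)-bimodule. For \(x\in N\), let
\[\lambda(x):=d\sigma(e_{11}\otimes x)|_W,\qquad\rho(x):=-d\sigma(e_{22}\otimes x)|_W.\]
These maps are bounded, linear, unital and adjoint preserving, and their ranges commute. For a projection \(f\), both \(\lambda(f)\) and \(1-\lambda(f)=\lambda(1-f)\) have spectrum in \(\{-1,0,1\}\), so \(\lambda(f)\) is a projection. It follows that \(\lambda\) maps orthogonal projections to orthogonal projections. Thus \(\lambda(a^2)=\lambda(a)^2\) for self-adjoint \(a\) with finite spectrum, and by continuity for all self-adjoint \(a\). So \(\lambda\) preserves anticommutators. It also preserves commutators, hence it is multiplicative. In the same way \(\rho\) preserves anticommutators and reverses commutators, so it is anti-multiplicative. By exponentiation,
\[\sigma(\diag(u,v))|_W=\lambda(u)\rho(v^*),\qquad u,v\in U(N).\]
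If projections \(f_m\) decrease to \(0\), then \(1-2f_m\to1\) in \(U(N)\), so \(\lambda(f_m)\to0\) and \(\rho(f_m)\to0\) strongly. Hence \(\lambda\) and \(\rho\) are normal. Thus \(W\) is a bimodule, and its central vectors are its \(D\)-invariant vectors.

\smallskip

Put \(X:=d\sigma(e_{12})\) and \(\zeta:=Xw\). Since \([Z_1,X]=X\) and \([Z_2,X]=-X\), we have \(\zeta\in W\). Both \(X\) and \(P_1\) commute with \(\sigma(D)\). So \(P_c\zeta=0\) by \eqref{eq:PD}, and for \(u\in U(N)\),
\[\|u\zeta-\zeta u\|=\|\sigma(\diag(u,u))\zeta-\zeta\|\leq4\|\sigma(\diag(u,u))\eta-\eta\|.\]
By Theorem~\ref{thm:CJ}, \(\|\zeta\|\) tends to \(0\) along the net.

\smallskip

It remains to bound \(w\) by \(\zeta\). The operator \([X,X^*]=Z_1-Z_2\) annihilates \(w\), so \(\|X^*w\|=\|Xw\|\). The unitary \(s:=\exp(\frac{i\pi}2(e_{12}+e_{21}))\) exchanges \(e_{11}\) and \(e_{22}\) by conjugation. Since \(P_2w=w\), the vector \(\sigma(s)w\) lies in \(\ran P_1\), and so it is orthogonal to \(w\). Therefore,
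\[\sqrt2\,\|w\|=\|\sigma(s)w-w\|\leq\tfrac\pi2\|(X+X^*)w\|\leq\pi\|\zeta\|.\qedhere\]
\end{proof}

\subsection{From one corner to the whole group}

We use the little noncommutative Grothendieck inequality of Pisier and Haagerup \cite[Thm.~A.1]{Haagerup}.

\begin{thm}[Pisier, Haagerup]\label{thm:GT}
For every bounded linear map \(\Lambda\) from a \(C^*\)-algebra to a Hilbert space, there are states \(\varphi,\psi\) such that
\[\|\Lambda(x)\|^2\leq\|\Lambda\|^2\big(\varphi(x^*x)+\psi(xx^*)\big)\quad\text{for all }x.\]
\end{thm}

The point of the next estimate is that its constant grows only like \(\sqrt r\).

\begin{prop}\label{prop:global}
Let \(N\) be a \(\II_1\)-factor, let \(r\) be even, and put \(G:=U(M_r(N))\) and \(e:=e_{11}+e_{22}\). If a representation \(\sigma\) of \(G\) has level at most \(k\), then every \(U(r)\)-invariant vector \(\eta\) satisfies
\[\|\eta-P_G\eta\|\leq170\,k\sqrt r\,\|\eta-P_e\eta\|.\]
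\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Define \(\Lambda(y):=d\sigma(e_{12}\otimes y)\eta\) for \(y\in N\). The operator \(d\sigma(e_{12}\otimes y)\) annihilates \(P_e\eta\), so
\[\|\Lambda\|\leq4k\|\eta-P_e\eta\|.\]
Let \(x=(x_{ab})\in M_r(N)\) have zero diagonal. The vectors \(d\sigma(e_{ab}\otimes x_{ab})\eta\), for \(a\neq b\), transform under distinct characters of the diagonal torus of \(U(r)\). Hence they are pairwise orthogonal. Applying a permutation matrix, we see that their norms are \(\|\Lambda(x_{ab})\|\). By Theorem~\ref{thm:GT},
\[\|d\sigma(x)\eta\|^2=\sum_{a\neq b}\|\Lambda(x_{ab})\|^2\leq\|\Lambda\|^2\Big(\sum_b\varphi\big((x^*x)_{bb}\big)+\sum_a\psi\big((xx^*)_{aa}\big)\Big)\leq2r\|\Lambda\|^2\|x\|^2.\]
Now view \(M_r(N)\) as \(M_2(M_{r/2}(N))\). Every rotation is \(\exp(x)\) for a skew-adjoint \(x\) with zero diagonal and \(\|x\|\leq\pi/2\). So it moves \(\eta\) by at most \(\|d\sigma(x)\eta\|\leq\frac\pi2\sqrt{2r}\,\|\Lambda\|\). By Lemma~\ref{lem:gen}(2) and \eqref{eq:hull},
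\[\|\eta-P_G\eta\|\leq19\cdot\tfrac\pi2\sqrt{2r}\cdot4k\,\|\eta-P_e\eta\|\leq170\,k\sqrt r\,\|\eta-P_e\eta\|.\qedhere\]
\end{proof}

\section{Proof of the main theorem}

\subsection{One martingale increment}

In this subsection \(M\) is a \(\II_1\)-factor with property (T), \(G:=U(M)\), and \(q\in M\) is a projection of trace \(1/4\).

\begin{prop}\label{prop:incr}
Every almost invariant net \((\sigma_i,\xi_i)\) for \(G\) satisfies \(\|P_q\xi_i-P_G\xi_i\|\to0\).
\end{prop}

Fix such a net, and a projection \(p\) of trace \(1/4\) orthogonal to \(q\). For every multiple \(r\) of \(4\), choose an identification \(pMp=M_r(N_r)\), and put \(e_r:=e_{11}+e_{22}\leq p\). We begin with the estimate on this small corner.

\begin{claim}\label{clm:local}
\(\limsup_i\|(1-P_{e_r})P_q\xi_i\|\leq6/r\).
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:local}]
Let \(s:=e_{11}+\dotsb+e_{44}\). Then \(\tau(q)=(n-1)\tau(s)\) with \(n=r/4+1\). Apply Proposition~\ref{prop:level} to the pair \(s,q\) with \(k=1\). We get a compact group \(B\), and a projection \(S_i\) in each representation \(\sigma_i\). Since \(\|P_B\xi_i-\xi_i\|\to0\),
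\[\limsup_i\|(P_q-S_i)\xi_i\|\leq\binom{n+1}{2}^{-1/2}\leq\frac{\sqrt2}{n}\leq\frac6r.\]
The vectors \(S_i\xi_i\) form an almost invariant net for \(G_s\), in representations of level at most one. Moreover, \(sMs=M_2(e_rMe_r)\), and \(e_rMe_r\) has property (T) because \(\tau(e_r)=1/(2r)\). By Proposition~\ref{prop:one}, \(\|(1-P_{e_r})S_i\xi_i\|\to0\). The claim follows from the triangle inequality.
\end{proof}

\begin{claim}\label{clm:global}
\(\|(1-P_p)P_q\xi_i\|\to0\).
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:global}]
Fix \(k\geq1\), and apply Proposition~\ref{prop:level} to the pair \(p,q\), for which \(n=2\). The resulting projections \(S_i\) do not depend on \(r\), and they satisfy
\begin{equation}\label{eq:tail}
\limsup_i\|(P_q-S_i)\xi_i\|\leq(k+2)^{-1/2}.
\end{equation}
The vectors \(S_i\xi_i\) form an almost invariant net for \(G_p\), in representations of level at most \(k\).

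\smallskip

Fix \(r\), and put \(\eta_i:=P_{U(r)}S_i\xi_i\in\ran S_i\), where \(U(r)\leq G_p\). Then \(\|\eta_i-S_i\xi_i\|\to0\). The projection \(S_i\) commutes with \(P_{e_r}\), and \(S_i\leq P_q\). So by Claim~\ref{clm:local},
\[\limsup_i\|(1-P_{e_r})\eta_i\|=\limsup_i\|S_i(1-P_{e_r})P_q\xi_i\|\leq6/r.\]
Proposition~\ref{prop:global}, applied to the representation of \(G_p\) on \(\ran S_i\), now gives
\[\limsup_i\|(1-P_p)S_i\xi_i\|=\limsup_i\|(1-P_p)\eta_i\|\leq170\,k\sqrt r\cdot\frac6r.\]
Letting \(r\to\infty\), we see that the left-hand side is \(0\). By \eqref{eq:tail}, \(\limsup_i\|(1-P_p)P_q\xi_i\|\leq(k+2)^{-1/2}\). Finally, let \(k\to\infty\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:incr}]
Claim~\ref{clm:global} holds for every ordered pair of orthogonal projections of trace \(1/4\). Applying it to \((p,q)\) and to \((q,p)\), and using \(P_pP_q=P_qP_p\), we get \(\|P_p\xi_i-P_q\xi_i\|\to0\).

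\smallskip

Now let \(f\) be any projection of trace \(1/4\). Since \(\tau(f\vee q)\leq1/2\), some projection of trace \(1/4\) is orthogonal to both \(f\) and \(q\). Hence \(\|P_f\xi_i-P_q\xi_i\|\to0\). So the vectors \(z_i:=P_q\xi_i\) satisfy
\[\|z_i-P_fz_i\|\to0\quad\text{for every projection \(f\) of trace \(1/4\).}\]
Apply Lemma~\ref{lem:gen}(1) to \(M\), and then to each of the four resulting corners. This gives a finite set \(\mathcal E\) of projections of trace \(1/4\), such that every element of \(G\) is a product of \(25\) elements of \(\bigcup_{f\in\mathcal E}G_f\). By \eqref{eq:hull},
\[\|z_i-P_Gz_i\|\leq50\max\nolimits_{f\in\mathcal E}\|z_i-P_fz_i\|\to0.\]
Since \(P_Gz_i=P_G\xi_i\), the proof is complete.
\end{proof}

We convert this into the form required by Theorem~\ref{mthm2}.

\begin{cor}\label{cor:incr}
For every \(\epsilon>0\) there is a compactly supported probability measure \(\mu\) on \(G\) such that
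\[\|\sigma(\mu)(P_q-P_G)\|\leq\epsilon\quad\text{for every representation }\sigma\text{ of }G.\]
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:incr}]
Suppose this fails for some \(\epsilon\). Let \(\mathcal F\) be a nonempty finite set of symmetric compactly supported probability measures on \(G\), and put
\[m:=|\mathcal F|,\qquad\nu_{\mathcal F}:=\frac12\delta_1+\frac1{2m}\sum\nolimits_{\nu\in\mathcal F}\nu.\]
Take a representation \(\sigma_{\mathcal F}\) in which the inequality fails for the convolution power \(\nu_{\mathcal F}^{*m^2}\). The operator \(A:=\sigma_{\mathcal F}(\nu_{\mathcal F})\) satisfies \(0\leq A\leq1\). Passing to adjoints, we find a unit vector \(\zeta\) for which \(\xi_{\mathcal F}:=A^{m^2}\zeta\) satisfies
\begin{equation}\label{eq:fail}
\|(P_q-P_G)\xi_{\mathcal F}\|>\epsilon.
\end{equation}
By the spectral theorem,
\[\langle(1-A)\xi_{\mathcal F},\xi_{\mathcal F}\rangle\leq\max_{0\leq t\leq1}(1-t)t^{2m^2}\leq\frac1{2m^2}.\]
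Hence, for every \(\nu\in\mathcal F\),
\[\int_G\|\sigma_{\mathcal F}(g)\xi_{\mathcal F}-\xi_{\mathcal F}\|^2\,d\nu(g)=2\big\langle(1-\sigma_{\mathcal F}(\nu))\xi_{\mathcal F},\xi_{\mathcal F}\big\rangle\leq\frac2m.\]
The integrand is unchanged under \(g\mapsto g^{-1}\), so there is no loss in testing only symmetric measures. Thus \((\sigma_{\mathcal F},\xi_{\mathcal F})\), directed by inclusion, is an almost invariant net. Then \eqref{eq:fail} contradicts Proposition~\ref{prop:incr}.
\end{proof}

\subsection{From the factor to the group}

Suppose that \(M\) has property (T). Choose projections \(1=q_0\geq q_1\geq\dotsm\) with \(\tau(q_j)=4^{-j}\), and put \(L_j:=G_{q_j}\). These are closed subgroups of \(U(M)\), and \(\operatorname{diam}L_j\leq2^{1-j}\).

\smallskip

The factor \(q_jMq_j\) has property (T), and \(q_{j+1}\) has normalized trace \(1/4\) in it. By Corollary~\ref{cor:incr}, there is a compactly supported probability measure \(\mu_j\) on \(L_j\) such that
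\[\big\|\sigma(\mu_j)\big(P_{L_{j+1}}-P_{L_j}\big)\big\|\leq2^{-j-2}\]
for every representation \(\sigma\) of \(L_j\), and in particular for every representation of \(U(M)\). These bounds sum to \(1/2\). By Theorem~\ref{mthm2}, \(U(M)\) has property (T).

\subsection{From the group to the factor}

Suppose that \(M\) does not have property (T). Then there is a net of unit vectors \(\zeta_i\), in bimodules without nonzero central vectors, such that \(\|x\zeta_i-\zeta_ix\|\to0\) for every \(x\in M\). Consider the normal states
\[\varphi_i(x):=\langle x\zeta_i,\zeta_i\rangle,\qquad\psi_i(x):=\langle\zeta_ix,\zeta_i\rangle.\]
Every weak\(^*\) cluster point of either net is a tracial state on \(M\), and hence equals \(\tau\). So \((\varphi_i,\psi_i)\to(\tau,\tau)\) weakly in \(M_*\oplus M_*\). By Mazur's theorem, convex combinations from any tail of the net approximate \((\tau,\tau)\) in norm. A convex combination with weights \(c_i\) is realized by the unit vector \(\bigoplus_i\sqrt{c_i}\,\zeta_i\) in the direct sum of the bimodules.

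\smallskip

Let \(Q\subseteq U(M)\) be compact, let \(\epsilon>0\), and let \(F\) be a finite \(\epsilon\)-dense subset of \(Q\). By the above, there is a unit vector \(\zeta\), in a bimodule without nonzero central vectors, such that \(\|v\zeta-\zeta v\|\leq\epsilon\) for all \(v\in F\), and whose two states are within \(\epsilon^2\) of \(\tau\). If \(u\in Q\), \(v\in F\) and \(\|u-v\|_2\leq\epsilon\), then \(\|(u-v)\zeta\|^2\leq5\epsilon^2\) and \(\|\zeta(u-v)\|^2\leq5\epsilon^2\). Consequently,
\[\sup\nolimits_{u\in Q}\|u\zeta u^*-\zeta\|\leq(1+2\sqrt5)\,\epsilon.\]
Conjugation on this bimodule is a representation of \(U(M)\) without nonzero invariant vectors. As \(Q\) and \(\epsilon\) are arbitrary, \(U(M)\) does not have property (T). This completes the proof of Theorem~\ref{mthm1}. \qed

\appendix

\section{Unitary groups of arbitrary factors}\label{app:inf}

For infinite factors no rigidity of the algebra is needed, because of Bekka's theorem that \(U(\ell^2)\), with the strong operator topology, has property (T) \cite{Bekka}.

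\begin{cor}\label{cor:all}
Let \(M\) be a factor. Then \(U(M)\), with the strong operator topology, has property (T) if and only if \(M\) is a matrix algebra, an infinite factor, or a \(\II_1\)-factor with property (T).
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The unitary group of a matrix algebra is compact, and \(\II_1\)-factors are covered by Theorem~\ref{mthm1}. So let \(M\) be infinite. Write \(M=N\mathbin{\bar\otimes}B(\ell^2)\), and put \(L:=1\otimes U(\ell^2)\). By Bekka's theorem, it suffices to show that an \(L\)-invariant vector \(\xi\) of a representation \(\sigma\) of \(U(M)\) is \(U(M)\)-invariant.

\smallskip

Let \(p_n\) be the projection onto the first \(n\) coordinates of \(\ell^2\). Choose \(v_m\in L\) such that \(v_m(1\otimes p_n)v_m^*\to0\) strongly as \(m\to\infty\). If a unitary \(u\) is the identity on the complement of \(1\otimes p_n\), then \(v_muv_m^*\to1\) strongly. Hence
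\[\|\sigma(u)\xi-\xi\|=\|\sigma(v_muv_m^*)\xi-\xi\|\to0,\]
so \(u\) fixes \(\xi\). As \(n\) varies, these unitaries are dense in \(U(M)\), because \(\exp(i(1\otimes p_n)a(1\otimes p_n))\to e^{ia}\) strongly for every self-adjoint \(a\in M\).
\end{proof}

\end{document}
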